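\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ptl}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\intt}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Fixed degree and the H\"older exponent]{Submanifolds of fixed degree and the H\"older exponent of Carnot groups}
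\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Gromov's H\"older equivalence problem in Carnot groups of arbitrary step. The problem asks for the supremum $\alpha(G)$ of the H\"older exponents of local homeomorphisms from Euclidean space to the group $G$. We show that a singular triangulation of a compact quotient of $G$ by cells of small degree can be turned into a H\"older homeomorphism, while a submanifold of small degree gives an upper bound for $\alpha(G)$. The two estimates coincide for all the jet groups $J^m(\rr^p,\rr^r)$ and their products, and so the problem is solved for a class containing groups of every step. In particular, the exponent of every Engel structure is $1/2$. For every rational Carnot group of step $s\ge2$ we obtain an explicit lower bound larger than $1/s$.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

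The purpose of this paper is to compute H\"older exponents of Carnot groups by means of submanifolds of given degree. A Carnot group of step $s$ is a simply connected Lie group $G$ whose Lie algebra has a grading $V_1\oplus\cdots\oplus V_s$ generated by $V_1$. We denote by $n$ its dimension, by $Q=\sum_j j\dim V_j$ its homogeneous dimension and by $d_c$ its Carnot-Carath\'eodory distance. The \emph{degree} of a submanifold $\Sigma\subset G$ is the largest homogeneous dimension of the flags induced on its tangent spaces, see \cite[0.6.B]{Gromov} and \cite{MV}. Citti, Giovannardi and Ritor\'e \cite{CGR} studied the area $A_d$ of submanifolds of degree $d$ and the deformations which preserve the degree. They found that some submanifolds have many such deformations, while others, such as a plane in the Engel group, have none.

One of the reasons for asking how flexible these submanifolds are is the \emph{H\"older equivalence problem} of Gromov \cite[0.5]{Gromov}, \cite{Pansu}. It consists in finding the supremum $\alpha(G)$ of the numbers $\alpha$ such that there is an $\alpha$-H\"older homeomorphism from an open set of $\rr^n$ onto an open set of $(G,d_c)$. The exponential map gives $\alpha(G)\ge1/s$. Gromov proved that $\alpha(G)\le(n-1)/(Q-1)$, and he improved this bound when there are enough regular horizontal immersions, obtaining $(p+1)/(p+2)$ for the Heisenberg group of dimension $2p+1$. Other proofs and extensions of these upper bounds appeared in \cite{Pansu,Zust,BKP,HMS}. None of these works improves the lower bound $1/s$, which is expected in \cite{BKP} to be optimal for $s=2$. On the other hand, Wenger and Young \cite{WY} constructed H\"older discs of any exponent less than $2/(s+1)$, and maps of degree one to the first Heisenberg group of any exponent less than $2/3$. Their maps are far from being injective.

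We obtain two estimates in terms of the degree. The first one, Theorem~\ref{th:upper}, is an elementary variant of Gromov's argument. Any smooth submanifold $\Sigma$ of positive codimension, deformable or not, gives
\begin{equation}
\label{intro:upper}
\alpha(G)\le\frac{n-\dim\Sigma}{Q-\deg\Sigma}.
\end{equation}
The second one is the main result of the paper. Assume that $G$ has rational structure constants, so that it has a compact quotient $M$. We call a sequence $(d_1,\ldots,d_n)$ \emph{admissible} if the identity of $M$ is homotopic to a map taking the $k$-skeleton, for every $k$, into a semialgebraic set of dimension at most $k$ whose $k$-dimensional strata have degree at most $d_k$. No injectivity is required. Theorems~\ref{th:integrable} and \ref{th:main} show that
\begin{equation}
\label{intro:lower}
\alpha(G)\ge\min\Big\{\frac1{d_1},\frac2{d_2},\ldots,\frac{n-3}{d_{n-3}},\frac{n-2}{Q-2}\Big\}.
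\end{equation}
Using cells ruled by horizontal curves we deduce in Corollary~\ref{cor:general} that $\alpha(G)>1/s$ for every rational group of step $s\ge2$, with an explicit bound.

The method is sharp for the group $J^m(\rr^p,\rr^r)$ of $m$-jets of maps $\rr^p\to\rr^r$, which has step $m+1$. In Theorem~\ref{th:jets} we prove that, for all $m,p,r\ge1$,
\begin{equation}
\label{intro:jets}
\alpha\big(J^m(\rr^p,\rr^r)\big)=\min_{0\le l\le m}\
\frac{p+r\binom{p+l}{l}}{p+r\sum_{i=0}^l(m+1-i)\binom{p+i-1}{i}}.
\end{equation}
For $m=r=1$ this is the value of Gromov's upper bound in the Heisenberg groups. For the Engel group $J^2(\rr,\rr)$, and hence for the Engel structures considered in \cite{CGR}, it equals $1/2$. For $J^m(\rr,\rr)$ with $m\ge3$ it lies strictly between $1/s$ and $(n-1)/(Q-1)$. Taking products we get the exponent of every Carnot group of dimension at most five, except for the free group of rank two and step three. We do not compute $\alpha(G)$ for an arbitrary Carnot group, and we do not decide whether the supremum is attained.

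The homeomorphisms are obtained as conjugacies, in the manner of Shub \cite{Shub}, between a dilation $\delta_\la$ and an expanding map with much smaller Lipschitz constant. The dilation multiplies the volume of a $k$-cell of degree $d_k$ by at most $\la^{d_k}$. If this stretching is shared equally by the $k$ directions, each of them is stretched by $\la^{d_k/k}$, and this explains \eqref{intro:lower}. The use of horizontal singular triangulations together with dilations is due to Young \cite{Young}. From \cite{WY} we take the observation that no estimate is needed at the points sent to cells of lower dimension, since this happens at most $n$ times along an orbit. In order to keep the maps injective we replace cells by handles, and we use finger moves and the Whitney trick as Shub and Sullivan \cite{SS} did for fitted diffeomorphisms. The essential point is that each handle is crossed a number of times bounded independently of $\la$. Hence the contraction in the normal directions is bounded, and it can be compensated at a negligible cost.

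The paper is organized as follows. Section~\ref{sc:prelim} contains the notation and the tools from piecewise linear and semialgebraic topology. In Section~\ref{sc:upper} we prove \eqref{intro:upper}. In Section~\ref{sc:admissible} we introduce admissible and integrable sequences of degrees and give the two basic examples. Section~\ref{sc:integrability} is devoted to the integrability of admissible sequences, and Section~\ref{sc:homeo} to the construction of the homeomorphisms. Finally, in Section~\ref{sc:examples} we prove \eqref{intro:jets} and discuss some examples.

\section{Preliminaries}
\label{sc:prelim}

\subsection{Degree in a Carnot group}
Let $G$ be a Carnot group of step $s\ge2$, so that $n\ge3$. The dilation $\delta_\la$ is the automorphism acting on $V_j$ as multiplication by $\la^j$. We fix a left-invariant Riemannian metric $g$ making the layers orthogonal, with distance $d_g$ and $k$-dimensional measure $\vol_k$. We have $d_g\le d_c$, both distances have the same bounded sets and the same topology, and $d_c(\delta_\la x,\delta_\la y)=\la d_c(x,y)$. Lipschitz constants always refer to $d_g$. For $\la\ge1$ we have $\Lip(\delta_\la)=\la^s$ and $\Lip(\delta_\la^{-1})=\la^{-1}$.

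Take a left-invariant orthonormal frame adapted to the layers, give degree $j$ to its elements in $V_j$, and let $w_1\ge\cdots\ge w_n$ be these degrees. The degree of a wedge product of elements of the frame is the sum of their degrees. The degree of a $k$-plane is the largest degree appearing in the expansion of a $k$-vector representing it, and $\deg\Sigma$ is the largest degree of a tangent space of $\Sigma$. The pointwise degree is lower semicontinuous, see \cite[\S~2]{CGR}. Every $k$-plane has degree at most $Q-n+k$. If it contains a non-zero horizontal vector, that is, a vector in $V_1$, then its degree is at most
\begin{equation}
\label{eq:ek}
e_k:=1+w_1+\cdots+w_{k-1}.
\end{equation}
If $\Sigma$ has dimension $k$ and degree at most $d$, the definition gives
\begin{equation}
\label{eq:volume}
\vol_k(\delta_\la\Sigma)\le\la^d\vol_k(\Sigma),\qquad\la\ge1.
\end{equation}
The limit of $\la^{-d}\vol_k(\delta_\la\Sigma)$ as $\la\to\infty$ is the area $A_d(\Sigma)$ of \cite{CGR}.

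\subsection{Compact quotients and semialgebraic sets}
We say that $G$ is \emph{rational} if some basis adapted to the layers has rational structure constants. The exponentials of the elements of this basis lying in $V_1$ generate a cocompact lattice $\Ga$, and $\delta_\la\Ga\subset\Ga$ for every positive integer $\la$. We set $M:=\Ga\backslash G$. Left-invariant vector fields and degrees are defined on $M$. As $G$ is contractible, a map $M\to M$ is homotopic to the identity if and only if it has a $\Ga$-equivariant lift to $G$. We denote maps and their lifts by the same letter.

The manifold $M$ has a well-known affine structure. Let $D$ be the derivation equal to $j$ on $V_j$, regarded as an element of the semidirect product of the Lie algebra with $\rr D$. Then $\iota(x):=\Ad_xD-D$ is a triangular polynomial map in exponential coordinates, so it is a chart with polynomial inverse. Left translations are affine in this chart since $\iota(yx)=\Ad_y\iota(x)+\iota(y)$. Triangulating $M$ by affine simplices we identify it with a compact piecewise linear (PL) manifold. This identification is bi-Lipschitz, and the projection $G\to M$ is semialgebraic on bounded semialgebraic sets.

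We refer to \cite{BCR} for semialgebraic sets. We shall use that they have finite smooth stratifications, that finitely many subsets of a compact one can be triangulated simultaneously, and that the finite members of a semialgebraic family have bounded cardinality. A compact semialgebraic set of dimension at most $k$ has finite $k$-dimensional measure.

\begin{definition}
A compact semialgebraic subset of $G$ or $M$ is \emph{of type $(k,d)$} if its dimension is at most $k$ and its $k$-dimensional strata have degree at most $d$.
\end{definition}

By lower semicontinuity it is enough to check the degree on a dense subset of these strata. The type is preserved by taking finite unions and closed semialgebraic subsets. Notice that a compact semialgebraic set of dimension less than $k$ is of type $(k,d)$ for all $d$.

Shiota and Yokoi \cite{SY} proved that two compact polyhedra which are semialgebraically homeomorphic are PL homeomorphic. We need the following consequence.

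\begin{lemma}
\label{lem:straight}
Let $a_i:|K_i|\to|T|$ be finitely many semialgebraic embeddings between finite complexes of convex cells. Then there are homeomorphisms $\beta$ of $|T|$ and $\beta_i$ of $|K_i|$, mapping every cell onto itself, such that all the maps $\beta a_i\beta_i$ are PL.
\end{lemma}

\begin{proof}
Add to the list the identity $a_0$ of $K_0:=T$. Take a semialgebraic triangulation $t:|S|\to|T|$ such that $t^{-1}a_i(\sigma)$ is a subcomplex for every $i$ and every cell $\sigma$ of $K_i$. By \cite{SY} it is a PL ball, and its boundary is $t^{-1}a_i(\ptl\sigma)$. By coning, in order of increasing dimension, we obtain PL embeddings $b_i:|K_i|\to|S|$ with $b_i(\sigma)=t^{-1}a_i(\sigma)$. Set $\beta:=(tb_0)^{-1}$ and $\beta_i:=a_i^{-1}tb_i$. Then $\beta a_i\beta_i=b_0^{-1}b_i$.
\end{proof}

The maps $\beta$ and $\beta_i$ are joined to the identity by linear homotopies, which preserve each open cell.

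\subsection{Cubical complexes}
\label{ssc:cubes}
Dividing every $k$-simplex into $k+1$ cubes, a triangulation becomes a complex of cubes $[-1,1]^k$ glued by isometries of their faces. We fix once and for all such a PL cubical structure $K$ on $M$, with skeleta $K^{(k)}$. We use the same notation for its lifts to the coverings of $M$.

The following notions apply to any cubical structure on a closed PL $n$-manifold. Let $\sigma$ be a $k$-cube. In each $n$-cube containing $\sigma$ we write $\sigma=\{x_{k+1}=\cdots=x_n=1\}$ and we set
\[
u=(x_1,\ldots,x_k),\qquad v=(1-x_{k+1},\ldots,1-x_n).
\]
The \emph{dual cell} $\sigma^*$ is the union of the sets $\{u=0,\ 0\le v_i\le1\}$. It is a PL ball of dimension $n-k$ and a cone with vertex at the center of $\sigma$. Its boundary is the union of the duals of the cubes properly containing $\sigma$. The coordinates $(u,v)$ embed $\sigma\times\sigma^*$ in the manifold. We denote by $t\sigma$ and $t\sigma^*$ the images of these cones by the homothety of ratio $t$. The \emph{handles}
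\[
H_\sigma:=\tfrac12\sigma\times\tfrac12\sigma^*
\]
cover the manifold and have disjoint interiors. The \emph{index} of $H_\sigma$ is $\dim\sigma$.

For $0<a<1$ and $0<b\le1$ consider the odd function on $[-1,1]$ which is affine on $[0,a]$ and on $[a,1]$, takes $a$ to $b$ and fixes $1$. Applying it to all the coordinates of all the cubes we get a PL map $S_{a,b}$, homotopic to the identity, which depends semialgebraically on $(a,b)$. For $b<1$ it is a homeomorphism with inverse $S_{b,a}$, and
\begin{equation}
\label{eq:squeeze}
S_{1/2,b}(u,v)=(2bu,2(1-b)v)\qquad\text{on }H_\sigma.
\end{equation}
Given a subcomplex $L$, let $U(L)$ be the complement of the union of the cells $\tau^*$ with $\tau\not\subset L$. It is an open neighborhood of $L$. If $S_{a,1}(x)$ is interior to a cube $\tau$, then $x$ is at distance $O(a)$ from $\tau^*$. Therefore
\begin{equation}
\label{eq:retract}
S_{a,1}(E)\subset L\quad\text{if }E\subset U(L)\text{ is compact and }a\text{ is small enough}.
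\end{equation}

\subsection{Tools from PL topology}
Besides general position we shall use the following classical facts. Isotopies are PL, ambient and compactly supported, and $D^k=[-1,1]^k$.
\begin{enumerate}
\item[(T1)] If $n\ge2j+2$, two embeddings of a compact $j$-dimensional polyhedron in an $n$-manifold which are joined by a small homotopy are joined by a small isotopy \cite{BK}, \cite[Chapter~4]{DV}. Hence every homotopy starting at an embedding is uniformly approximated by the restriction of an isotopy.
\item[(T2)] (Whitney trick, \cite[Chapter~5]{RS}.) Consider two transverse submanifolds of complementary dimensions, both at least three. Suppose that two intersection points of opposite signs are joined by an arc in each submanifold, and that the resulting loop is contractible. Then the two points can be removed by an isotopy supported near a disc in general position bounded by the loop.
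\item[(T3)] (Disc theorem, \cite[Chapters~3 and 4]{RS}.) Two equally oriented embeddings of $D^n$ in the interior of a connected oriented $n$-manifold are related by an isotopy. The same holds for embeddings of the standard pair $(D^n,D^k)$ in a locally flat pair of connected oriented manifolds, when both orientations agree.
\end{enumerate}

\section{An upper bound for the H\"older exponent}
\label{sc:upper}

The next proof is a variant of Gromov's tube argument, see \cite[\S~3]{Pansu}. Since we are free to choose a transversal in the domain, a single foliation is enough and no $h$-principle is needed.

\begin{theorem}
\label{th:upper}
Let $\Sigma$ be a smooth submanifold of dimension $n-k<n$ and degree $q$ in a Carnot group $G$. Then $\alpha(G)\le k/(Q-q)$.
\end{theorem}

\begin{proof}
Near a point of maximum degree the spaces $T\Sigma\cap(V_1\oplus\cdots\oplus V_j)$ form subbundles, and this filtration is compatible with Lie brackets. Its associated graded space at the point is thus a graded subalgebra, as observed in \cite{MV}. So we may assume that $\Sigma$ is a subgroup $H$ invariant under dilations.

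Let $\pi:G\to G/H\cong\rr^k$ be the projection. As $G$ and $H$ are unimodular, $G/H$ has a $G$-invariant smooth measure $\nu$, which is multiplied by $\la^{Q-q}$ under $\delta_\la$. Hence the projection of any $d_c$-ball of radius $\rho$ has measure $c\rho^{Q-q}$.

Let $f$ be an $\alpha$-H\"older homeomorphism from an open set $\Omega\subset\rr^n$ onto an open set of $G$. Take a continuous section $\zeta:B\to f(\Omega)$ of $\pi$ over a closed ball $B\subset\rr^k$, and a smooth map $\gamma:B\to\Omega$ uniformly close to $f^{-1}\zeta$. Then $\pi f\gamma$ is close to the identity of $B$, and so its image contains an open set. On the other hand $f\gamma(B)$ is covered by $C\eps^{-k}$ balls of radius $C\eps^\alpha$. Therefore
\[
0<\nu(\pi f\gamma(B))\le C'\eps^{\alpha(Q-q)-k}
\]
for all small $\eps>0$, which implies $\alpha(Q-q)\le k$.
\end{proof}

\begin{example}
The quaternionic Heisenberg group of dimension $4m+3$ has $Q=4m+6$ and contains a horizontal subgroup of dimension $m$. Hence its exponent is at most $(m+1)/(m+2)$. For $m\ge3$ this improves the bound $(4m+1)/(4m+4)$ in \cite[Theorem~1]{BKP}.
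\end{example}

\section{Admissible degrees}
\label{sc:admissible}

From now on $G$ is rational. We always put $d_0:=0$.

\begin{definition}
A sequence of positive integers $(d_1,\ldots,d_n)$ is \emph{admissible} if there is a continuous map $\phi:M\to M$, homotopic to the identity, such that $\phi(K^{(k)})$ is contained in a set of type $(k,d_k)$ for every $k$. It is \emph{integrable} if we can take $\phi=h_0$, where $(x,\eps)\mapsto h_\eps(x)$ is continuous and semialgebraic on $M\times[0,\frac12]$, and $h_\eps$ is a homeomorphism for all $\eps>0$.
\end{definition}

By cellular approximation, admissibility does not depend on the cell structure of $M$.

\subsection{Ruled cells}
There is a continuous semialgebraic map $c:G\times[0,1]\to G$ such that $c(x,\cdot)$ is a piecewise smooth horizontal path from the identity to $x$. Indeed, choose a basis $Y_1,\ldots,Y_n$ of the Lie algebra made of iterated brackets of elements of $V_1$. If $Y_i=[X_1,[X_2,\ldots]]$, let $E_i(t)$ be the corresponding group commutator of $\exp(tX_1),\exp X_2,\ldots$ Its logarithm is $tY_i$ modulo higher layers. So $(t_1,\ldots,t_n)\mapsto E_1(t_1)\cdots E_n(t_n)$ is a triangular polynomial bijection. It writes each $x$ as a word of fixed length in horizontal exponentials which depend polynomially on $x$, and $c(x,\cdot)$ is the path described by this word.

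Let $P$ be a compact polyhedron of dimension at most $k-1$. Two continuous semialgebraic maps $\phi_0,\phi_1:P\to G$ are joined by the \emph{ruled homotopy}
\begin{equation}
\label{eq:ruled}
(y,t)\longmapsto\phi_0(y)\,c\big(\phi_0(y)^{-1}\phi_1(y),t\big).
\end{equation}
Its image is of type $(k,e_k)$. In fact, by Sard's theorem, a dense set of points of the $k$-dimensional strata are images of points where \eqref{eq:ruled} is a smooth immersion of rank $k$, and there the derivative in $t$ is a non-zero horizontal tangent vector. Notice that \eqref{eq:ruled} commutes with left translations.

\begin{proposition}
\label{prop:ruled}
The sequence $(e_1,\ldots,e_n)$ defined in \eqref{eq:ek} is admissible.
\end{proposition}

\begin{proof}
Let $\phi$ be the identity on the vertices of $K$ in $G$. Once an equivariant map $\phi$ is defined on $K^{(k-1)}$, we choose a $k$-cube $\sigma$ in each $\Ga$-orbit and regard it as a cone over $\ptl\sigma$. We extend $\phi$ to $\sigma$ by the ruled homotopy from a constant to $\phi|_{\ptl\sigma}$, and to the other $k$-cubes by equivariance.
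\end{proof}

\subsection{Jet groups}
\label{ssc:jets}
Let $A$ be the space of polynomial maps $\rr^p\to\rr^r$ of degree at most $m$. The group $G=J^m(\rr^p,\rr^r)$ is $\rr^p\times A$ with the product
\[
(x,P)(x',P')=(x+x',P+P'(\cdot-x)).
\]
We identify $(x,P)$ with the jet $j^m_xP$ and use the coordinates $x_i$ and $u^a_I=\ptl^IP^a(x)$, where $|I|\le m$ and $1\le a\le r$. An adapted left-invariant frame is given by the total derivatives
\[
\frac{\ptl}{\ptl x_i}+\sum_{a}\sum_{|I|<m}u^a_{I+1_i}\frac{\ptl}{\ptl u^a_I},
\]
of degree one, and the \emph{vertical} fields $\ptl/\ptl u^a_I$, of degree $m+1-|I|$. The group is rational, and $\Ga$ projects onto $\zz^p$. For every function $u$ of class $C^{m+1}$ the graph $x\mapsto j^m_xu$ is horizontal. We define
\begin{equation}
\label{eq:dk}
d_k:=\begin{cases}k,&k\le p,\\
p+\text{the sum of the $k-p$ largest degrees of vertical fields},&k\ge p.\end{cases}
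\end{equation}
For $k\le p$ and $r=1$, horizontal cells as in the next result were constructed by Young \cite{Young}. The complex $X_p$ in the proof is an inflation in the sense of \cite{BWW}.

\begin{proposition}
\label{prop:jets}
The sequence \eqref{eq:dk} is admissible in $J^m(\rr^p,\rr^r)$.
\end{proposition}

\begin{proof}
Fix a $\zz^p$-invariant triangulation of $\rr^p$ with vertex set $\zz^p$. Take an invariant semialgebraic partition of unity $(\chi_z)_{z\in\zz^p}$ of class $C^{m+1}$, with $\chi_z$ compactly supported in the open star of $z$. Triangulate the fibers $A_z:=\{z\}\times A$ by affine simplices in a $\Ga$-invariant way. Let $X$ be the simplicial complex given by the union of the joins $A_{z_0}*\cdots*A_{z_j}$ over all the simplices $[z_0,\ldots,z_j]$ of $\rr^p$. The formula
\[
\Phi\Big(\sum_it_i(z_i,P_i)\Big):=j^m_x\Big(\sum_i\chi_{z_i}P_i\Big),\qquad x=\sum_it_iz_i,
\]
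defines a continuous equivariant map $\Phi:X\to G$, semialgebraic on each simplex.

A simplex $\sigma_0*\cdots*\sigma_j$ of $X$, with $\emptyset\ne\sigma_i\subset A_{z_i}$, has dimension $j+l$, where $l=\sum\dim\sigma_i$ is its \emph{vertical dimension}. For $k\ge p$ let $X_k$ be the subcomplex of simplices with $l\le k-p$. For $k<p$ let $X_k$ be the $k$-skeleton of $X_p$. In both cases $\dim X_k\le k$. If $k\le p$, the images of the simplices of $X_k$ are horizontal. If $k>p$, a $k$-simplex of $X_k$ has $j=p$. Where $\Phi$ has rank $k$ on it, the tangent space of the image is spanned by $p$ horizontal vectors, obtained by moving $x$, and by $k-p$ vertical vectors, obtained by moving the $P_i$. Hence $\Phi$ takes finite subcomplexes of $X_k$ to sets of type $(k,d_k)$.

We claim that $X_k$ is $(k-1)$-connected. It is enough to consider $k=p+l$ with $l\ge0$. Choose a vertex $o_z$ in each $A_z$ and split its chain complex as $\zz o_z\oplus\bar C_z$, where $\bar C_z$ is the kernel of the augmentation. The chain complex of $X$ is generated by the products $[z_0,\ldots,z_j]\otimes\sigma_0\otimes\cdots\otimes\sigma_j$, and when the boundary operator removes $z_i$ it applies the augmentation to $\sigma_i$. So it splits as
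\[
C_*(\rr^p)\oplus\bigoplus_\Delta\Big(C_*(\rr^p,\rr^p\smallsetminus\operatorname{st}\Delta)\otimes\bigotimes_{z\in\Delta}\bar C_z\Big),
\]
where $\Delta$ runs over the simplices of $\rr^p$, $z$ over the vertices of $\Delta$, and $\operatorname{st}\Delta$ is the open star. The complex of $X_k$ is obtained by keeping the part of degree at most $l$ of each $\bigotimes\bar C_z$. As $\bigotimes\bar C_z$ is free and acyclic, this part has homology only in degree $l$. The first factor has homology $\zz$, concentrated in degree $p$. By the K\"unneth formula the reduced homology of $X_k$ vanishes in degrees less than $k$.

It remains to check that $X_k$ is simply connected if $k\ge2$. In an edge loop, an edge contained in a fiber can be pushed across a triangle with third vertex in an adjacent fiber. So we may assume that consecutive vertices lie in different fibers. Then any vertex $y\in A_z$ of the loop can be replaced by $o_z$. If $l\ge1$, we use the cones from the two neighbors of $y$ over an edge path from $y$ to $o_z$ in $A_z$. If $l=0$, the vertices $y$ and $o_z$ have the same link, which is connected since $p\ge2$, and the suspension of this link is simply connected. After these replacements the loop lies in a copy of $\rr^p$. The claim follows from the Hurewicz theorem.

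Since $\Ga$ acts freely on the cubes of $K$ in $G$, the claim allows us to construct by induction an equivariant map $G\to X$ taking $K^{(k)}$ into $X_k$. Each cube goes into a finite subcomplex. The composition with $\Phi$ is the required map.
\end{proof}

\section{Integrability of admissible degrees}
\label{sc:integrability}

\begin{theorem}
\label{th:integrable}
Let $(d_1,\ldots,d_n)$ be an admissible sequence with $d_n=Q$ and $d_{n-1}=Q-1$. Assume that either
\begin{enumerate}
\item[(i)] $d_{n-2}=Q-2$, or
\item[(ii)] $G=J^m(\rr,\rr)$ and $d_{n-2}=Q-3$.
\end{enumerate}
Then the sequence is integrable.
\end{theorem}

\subsection{Cells of codimension at least three}
Let $\phi$ be a map as in the definition of admissibility, and let $L_k\supset\phi(K^{(k)})$ be sets of type $(k,d_k)$. Take a semialgebraic triangulation of $M$ in which all the $L_k$ are subcomplexes, and let $T$ be its cubical subdivision. Adding $T^{(k-1)}$ to $L_k$ does not change its type. So we may assume
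\begin{equation}
\label{eq:Lk}
T^{(k-1)}\subset L_k\subset T^{(k)},\qquad L_k=T^{(k)}\quad\text{if }d_k=Q-n+k.
\end{equation}
By Lemma~\ref{lem:straight}, $|T|$ is a PL manifold and there is a PL homeomorphism $|K|\to|T|$ homotopic to the identity of $M$. In this subsection dual cells and the maps $S_{a,b}$ refer to $T$. We set $U_k:=U(L_k)$. The complement of $U_k$ has dimension at most $n-k$.

\begin{lemma}
\label{lem:whitney}
Let $h:|K|\to|T|$ be a PL homeomorphism homotopic to the identity. Assume that $h(K^{(n-2)})\subset W:=U_{n-2}$, and that the restrictions of $h$ and $\phi$ to $K^{(n-3)}$ are homotopic in $W$. Then the sequence $(d_k)$ is integrable.
\end{lemma}

\begin{proof}
We shall modify $h$ by isotopies supported in $W$ so that
\begin{equation}
\label{eq:goal}
h(K^{(k)})\subset U_k
\end{equation}
for $k\le n-3$. The inclusion is then preserved for $k=n-2$, it holds for $k=n-1$ after a small perturbation, and it is trivial for $k=n$. By \eqref{eq:retract}, the family $h_\eps:=S_{a,1-\eps}\circ h$ with $a$ small proves the lemma.

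We first treat the cases $k\le j:=\min\{2,n-3\}$. If $n\ne5$ we have $n\ge2j+2$. By (T1) we can follow the given homotopy on $K^{(j)}$ by an isotopy. Then $h$ is close to $\phi$ on $K^{(j)}$, so that \eqref{eq:goal} holds for $k\le j$. By the homotopy extension property, $h$ and $\phi$ are now joined on $K^{(n-3)}$ by a homotopy in $W$ which is small on $K^{(j)}$.

If $n=5$, approximate $\phi|_{K^{(2)}}$ by an embedding $e$. By general position, $h|_{K^{(2)}}$ is joined to $e$ in $W$ by isotopies and finitely many crossings of two sheets at interior points of $2$-cubes. A crossing is undone by pulling one sheet back across the other, inside an arbitrarily thin neighborhood of a short arc joining them. We carry these arcs along the subsequent isotopies, keeping them away from the subsequent crossings. We obtain a finite union of arcs $C$ such that $h|_{K^{(2)}}$ is isotopic to embeddings which agree with $e$ on $K^{(1)}$ and have image in any given neighborhood of $e(K^{(2)})\cup C$. As the complement of $U_2$ has dimension at most three, a small isotopy moves $C$ into $U_2$. This gives \eqref{eq:goal} for $k\le2$, and completes the proof when $n\le5$.

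Assume now $n\ge6$. Since $M\smallsetminus W$ has dimension at most two, $\pi_1(W)=\Ga$. We keep $h$ in general position: the image of a $k$-cube misses the dual cells of dimension less than $n-k$, and meets those of dimension $n-k$ transversally. For small $a$ the map $S_{a,1}h:K^{(n-3)}\to L_{n-2}$ is cellular. Its lift to $G$ induces an equivariant chain map $h_\#$, and the coefficient of $\tau$ in $h_\#\sigma$ is the intersection number of $h(\sigma)$ and $\tau^*$. Likewise, the homotopy from $h$ to $\phi$ gives
\[
\phi_\#-h_\#=\ptl\Theta+\Theta\ptl,
\]
where $\Theta\sigma$ is the chain of the lift of $L_{n-2}$ whose coefficients are the intersection numbers of the track of $\sigma$ with the dual cells. We have $\Theta=0$ in degrees at most two.

Let $3\le k\le n-3$, and suppose that \eqref{eq:goal} holds and $\Theta=0$ in degrees less than $k$. Let $\sigma$ be a $k$-cube of $K$ and $\rho$ a $(k+1)$-cube of $L_{n-2}$. Join an interior point of $h(\sigma)$ to an interior point of $\rho^*$ by an arc in $W$, in any prescribed homotopy class. Both $h(K^{(k)})$ and the dual $(n-k)$-skeleton have codimension at least three, so the interior of the arc can be chosen to miss them. Push a small disc of $h(\sigma)$ along the arc and across $\rho^*$. This isotopy fixes $h(K^{(k-1)})$ and the other $k$-cubes. The track of $\sigma$ meets the dual $(n-k-1)$-skeleton exactly once, and either sign can be obtained by turning the disc. Thus we can change any coefficient of $\Theta$ in degree $k$ by $\pm1$, equivariantly, without changing the other coefficients in degrees at most $k$. After finitely many moves $\Theta=0$ in degree $k$, and so $h_\#\sigma=\phi_\#\sigma$ for all $k$-cubes.

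Now let $\tau\not\subset L_k$ be a $k$-cube. Since $\phi(\sigma)\subset L_k$, any two lifts of $h(\sigma)$ and $\tau^*$ have intersection number zero. So the points of $h(\sigma)\cap\tau^*$ are grouped in pairs satisfying the hypotheses of (T2) in $W$. By general position, the Whitney discs meet $h(K^{(k)})$ and the dual $(n-k)$-skeleton only along their boundary arcs, which are interior to $h(\sigma)$ and $\tau^*$. The Whitney moves remove these points and create no others. They are supported away from $h(K^{(k-1)})$ and from the dual $(n-k-1)$-skeleton, so $\Theta$ remains zero in degrees at most $k$. We obtain \eqref{eq:goal} for this $k$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integrable} in case \textup{(i)}]
By \eqref{eq:Lk}, $W$ is the complement of the dual $1$-skeleton of $T$. Both $K^{(n-2)}$ and $K^{(n-3)}\times[0,1]$ have dimension $n-2$, so the hypotheses of Lemma~\ref{lem:whitney} are achieved by general position.
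\end{proof}

\subsection{Cells of codimension two}
Let $G=J^m(\rr,\rr)$. Here $e_{n-2}=Q-3$, so we look for ruled cells of codimension two. The Whitney trick is not available and we move the cells along a horizontal flow.

\begin{lemma}
\label{lem:codim2}
There is a set $L\subset M$ of type $(n-2,Q-3)$ such that, for every neighborhood $O$ of $L$, some PL homeomorphism of $M$ homotopic to the identity takes $K^{(n-2)}$ into $O$.
\end{lemma}

\begin{proof}
Let $X=\ptl/\ptl u_m$, let $Y$ be the total derivative, and let $Z=[X,Y]=\ptl/\ptl u_{m-1}$. The flow $\varphi_t$ of $X$ preserves $X$ and $Z$, and takes $Y+tZ$ to $Y$.

By Thurston's jiggling lemma \cite{Thurston}, given a plane field of rank two on a closed $n$-manifold, there is a smooth triangulation whose closed $(n-2)$-simplices are transverse to it. We apply this to the span of $X$ and $Z$, and take a secant approximation in the affine charts \cite{Munkres}. We get a PL triangulation of $M$ whose $(n-2)$-skeleton $P$ is a finite union of closed affine simplices $\tau$ transverse to this span.

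The \emph{wall} of $\tau$ is the immersed hypersurface $(x,t)\mapsto\varphi_t(x)$, $x\in\tau$, $t\in\rr$. For each $x\in\tau$ there is exactly one $t=\psi(x)$ such that $Y+tZ\in T_x\tau\oplus\rr X$, that is, such that $Y$ is tangent to the wall at $(x,t)$. The function $\psi$ is smooth and semialgebraic on $\tau$. Let $\tau'$ be the image of the immersion $x\mapsto\varphi_{\psi(x)}(x)$. Along $\tau'$ the tangent space of the wall contains the horizontal plane. As $\tau'$ is a hypersurface of the wall, its tangent spaces contain non-zero horizontal vectors. So the union $P'$ of the sets $\tau'$ is of type $(n-2,Q-3)$. Fix $R$ larger than all the $|\psi|$, and for $E\subset P'$ write $\hat E:=\bigcup_{|t|\le R}\varphi_t(E)$. Then $P\subset\hat P'$.

The set of points $x\in P'$ such that $\varphi_t(x)\in P'$ for some $0<|t|\le2R$ has dimension at most $n-3$. Otherwise, by semialgebraic choice, there would be a smooth function $t\ne0$ on an open piece of some $\tau_1'$ such that $x\mapsto\varphi_{t(x)}(x)$ maps this piece onto an open piece of some $\tau_2'$. The two pieces would generate the same wall, and $Y$ would be tangent to it at the two times $0$ and $t(x)$, a contradiction.

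Let $E$ be a compact semialgebraic subset of $P'$, of dimension at most $n-3$, containing this set and such that $P'\smallsetminus E$ is a smooth $(n-2)$-manifold nowhere tangent to $X$. Since $\hat E$ is ruled by $X$, the set $L:=P'\cup\hat E$ is of type $(n-2,Q-3)$. Moreover, $(x,t)\mapsto\varphi_t(x)$ embeds $(P'\smallsetminus E)\times[-R,R]$ onto $\hat P'\smallsetminus\hat E$.

Given an open set $O\supset L$, choose a compact set $C\subset P'\smallsetminus E$ such that the segments $\varphi_{[-R,R]}(x)$ with $x\in P'\smallsetminus C$ lie in $O$. Take a smooth function $\chi\ge0$ with compact support in $P'\smallsetminus E$ and equal to one on $C$. The function $\varphi_t(x)\mapsto t\chi(x)$ on $\hat P'$ extends to a smooth function $b$ on $M$. The forward flow of $-bX$ maps each segment into itself and contracts those over $C$ to their midpoints. Hence, for a large time, it takes $P$ and a neighborhood $O'$ of $P$ into $O$.

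Finally, by general position $K^{(n-2)}$ can be moved off the dual graph of the triangulation. It can then be pushed into $O'$ along the segments joining this graph to $P$. We compose this map with a secant approximation of the above flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integrable} in case \textup{(ii)}]
Take a semialgebraic cubical structure in which the set $L$ of Lemma~\ref{lem:codim2} is a subcomplex, and apply the lemma with $O=U(L)$. Composing with $S_{a,1-\eps}$ and using \eqref{eq:retract}, we obtain a continuous semialgebraic family $h'_\eps$, homotopic to the identity, which consists of homeomorphisms for $\eps>0$ and satisfies $h'_0(K^{(n-2)})\subset L$.

By simplicial approximation we may assume that $\phi$ is semialgebraic. Applying \eqref{eq:ruled} to equivariant lifts we get a homotopy between $h_0'$ and $\phi$ on $K^{(n-3)}$ whose image is of type $(n-2,Q-3)$. We add this image and $L$ to $L_{n-2}$, and then we choose $T$ as in \eqref{eq:Lk}. For small $\eps>0$, the map $h'_\eps$ takes $K^{(n-2)}$ into $W$, and on $K^{(n-3)}$ it is homotopic to $\phi$ in $W$. We make it PL by Lemma~\ref{lem:straight}, using a subdivision of $T$ in which the dual cells are subcomplexes. As $W$ is a union of open cells of this subdivision, both properties are preserved, and Lemma~\ref{lem:whitney} applies.
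\end{proof}

\section{Construction of H\"older homeomorphisms}
\label{sc:homeo}

\begin{theorem}
\label{th:main}
Let $(d_1,\ldots,d_n)$ be an integrable sequence in a rational Carnot group $G$, and let $0<\alpha<\min_kk/d_k$. Then there are a $\Ga$-equivariant homeomorphism $f:G\to G$ and a constant $C$ such that
\[
d_c(f(x),f(y))\le C\,d_g(x,y)^\alpha\qquad\text{whenever }d_g(x,y)\le1.
\]
In particular, $f\circ\exp$ is a locally $\alpha$-H\"older homeomorphism of $\rr^n$ onto $(G,d_c)$.
\end{theorem}

In this section $\mu:=\max_kd_k/k$, $\la$ is a positive integer, and dual cells and handles refer to $K$. We say that a homeomorphism $F$ of $G$ is a \emph{$\la$-map} if $F(\gamma x)=\delta_\la(\gamma)F(x)$ for all $\gamma\in\Ga$. It induces a homeomorphism from $M$ onto the compact manifold $M_\la:=\delta_\la\Ga\backslash G$. We shall modify $\la$-maps by homeomorphisms of $M$ and $M_\la$ homotopic to the identity.

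\subsection{Counting crossings}
A \emph{crossing} of $F$ is a point of $F(\sigma)\cap\tau^*$, where $\sigma$ and $\tau$ are cubes in $G$ of the same dimension.

\begin{lemma}
\label{lem:count}
There is a constant $C$ such that for every $\la$ there is a PL $\la$-map $F_1$ with the following properties.
\begin{enumerate}
\item[(i)] $F_1(\sigma)\cap\tau^*=\emptyset$ if $\dim\tau>\dim\sigma$.
\item[(ii)] For a $k$-cube $\sigma$, the set $F_1(\sigma)$ meets the dual $(n-k)$-skeleton in at most $C\la^{d_k}$ points. For a $k$-cube $\tau$, the cell $\tau^*$ meets $F_1(K^{(k)})$ in at most $C$ points.
\item[(iii)] Near the preimage of each crossing, $F_1$ has the form $(u,v)\mapsto(\xi(u),\eta(v))$ in the coordinates of $\sigma\times\sigma^*$ and $\tau\times\tau^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_\eps$ be the family given by integrability and $B$ the Riemannian unit ball at the identity. For $\eps>0$ and $y\in B$ consider the $\la$-map
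\[
F_0(x):=\delta_\la(h_\eps(x))\,y.
\]
All the constants below are independent of $\la$, $\eps$ and $y$.

Let $\sigma$ be a $k$-cube and $E:=\delta_\la h_0(\sigma)$. By \eqref{eq:volume} we have $\vol_k(E)\le C\la^{d_k}$. For a $k$-cube $\tau$, the set of $y\in B$ such that $Ey$ meets $\tau^*$ is contained in the image of $(E\cap\tau^*B^{-1})\times\tau^*$ by the map $(a,b)\mapsto a^{-1}b$. This map is invariant under simultaneous left translations, so its differential is uniformly bounded there. By the area formula, this set has measure at most $C\vol_k(E\cap\tau^*B^{-1})$. The sets $\tau^*B^{-1}$ have bounded overlap. Hence the number of cells $\tau^*$ met by $Ey$ has mean value at most $C\la^{d_k}$ over $B$.

There are finitely many $\Ga$-orbits of cubes. So, with a larger $C$, we can find $y$ such that this number is at most $C\la^{d_k}$ for all $k$ and $\sigma$. Disjointness of compact sets is an open condition, so the same bound holds for $F_0(\sigma)$ if $\eps>0$ is small, and also after a small change of $y$. Fix such an $\eps$. By Sard's theorem we can choose $y$ so that the strata of the sets $F_0(\sigma)$ are transverse to those of the dual cells. Then $F_0$ satisfies (i), and each crossing is a transverse intersection at smooth interior points of $F_0(\sigma)$ and $\tau^*$.

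By equivariance we may take $\sigma$ in a fixed finite set of cubes and write $\tau=\gamma\tau_0$, with $\tau_0$ in this set. The finite sets $F_0(\sigma)\cap\gamma\tau_0^*$ belong to finitely many semialgebraic families, with parameters $(\la,\eps,y,\gamma)\in\rr\times[0,\frac12]\times G\times G$. So their cardinality is uniformly bounded. Moreover, a given $\tau^*$ meets $F_0(\sigma)$ for a bounded number of cubes $\sigma$, because $\delta_\la^{-1}(\tau^*y^{-1})$ has bounded diameter and the maps $h_\eps$ have uniformly bounded displacement. This proves (ii) for $F_0$.

Around each crossing in $M_\la$ take a small semialgebraic chart $\kappa:D^k\times D^{n-k}\to M_\la$ in which $F_0(\sigma)$ and $\tau^*$ are the two factors. Subdivide its domain by the coordinate hyperplanes, and subdivide $K$ in $M_\la$ so that the dual cells are subcomplexes. Applying Lemma~\ref{lem:straight} to $F_0$ and to these charts, we get a PL $\la$-map $F_1$ satisfying (i) and (ii), together with PL charts $\kappa$ with the same property.

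By (T3) for pairs, an isotopy supported near the crossing and preserving $\tau^*$ turns $\kappa$ into a product of embeddings $D^k\to\tau$ and $D^{n-k}\to\tau^*$. In the same way, an isotopy of the domain preserving $\sigma$ turns $F_1^{-1}\kappa$ into a product. After composing with these isotopies $F_1$ satisfies (iii). Near the crossing, $\sigma$ is the only cube of dimension at most $k$ involved, and $\tau^*$ the only dual cell of dimension at most $n-k$. So (i) and (ii) are preserved.
\end{proof}

\subsection{Distributing the stretching}
We fix $\Ga$-invariant PL identifications $\frac12\sigma\cong D^k$ and $\frac12\sigma^*\cong D^{n-k}$ for all the cubes. They do not depend on $\la$.

\begin{proposition}
\label{prop:iterates}
There is an integer $C_0\ge1$ such that for every $\la$ there are a $\la$-map $F$ and a constant $\Lambda=\Lambda(\la)$ satisfying
\[
\Lip(F^j)\le\Lambda\,(C_0\la^\mu)^j,\qquad\Lip(F^{-j})\le\Lambda\,C_0^{\,j},\qquad j\ge1.
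\]
\end{proposition}

\begin{proof}
Let $F_1$ be given by Lemma~\ref{lem:count}, and set $F_2:=S_{t,1/2}\circ F_1\circ S_{1/2,1-t}$ for small $t>0$. By \eqref{eq:squeeze}, the set $F_2(H_\sigma)\cap H_\tau$ is the image under $S_{t,1/2}$ of
\[
F_1\big((1-t)\sigma\times t\sigma^*\big)\cap\big(t\tau\times(1-t)\tau^*\big).
\]
As $t\to0$ this intersection lies in arbitrarily small neighborhoods of $F_1(\sigma)\cap\tau^*$. By compactness of $M$ and properties (i) and (iii), we can fix $t$ so that
\begin{equation}
\label{eq:index}
F_2(H_\sigma)\cap H_\tau=\emptyset\qquad\text{if }\dim\tau>\dim\sigma,
\end{equation}
and so that the following holds when $\dim\tau=\dim\sigma=k$. The set $H_\sigma\cap F_2^{-1}(H_\tau)$ is a union of boxes $a_i(D^k)\times D^{n-k}$, one for each crossing, on which
\begin{equation}
\label{eq:boxes}
F_2(a_i(u),v)=(u,b_i(v)).
\end{equation}
Here $a_i:D^k\to\intt D^k$ and $b_i:D^{n-k}\to\intt D^{n-k}$ are PL embeddings. The $a_i$ associated to a given $\sigma$ have disjoint images and there are at most $C\la^{\mu k}$ of them. The $b_i$ associated to a given $\tau$ have disjoint images and there are at most $C$ of them. Factors of dimension zero are ignored in what follows.

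The interior of $D^k$ contains $C\la^{\mu k}$ disjoint copies of $D^k$ scaled by $c\la^{-\mu}$, where $c>0$ is independent of $\la$. By repeated use of (T3) there is an isotopy $a_{\sigma,\theta}$ of $D^k$, $0\le\theta\le1$, fixed near the boundary, such that all the maps $a_{\sigma,1}^{-1}a_i$ are similarities of ratio $c\la^{-\mu}$. We allow reflections, and for $k=1$ we keep the order of the intervals. In the same way there is an isotopy $b_{\tau,\theta}$ of $D^{n-k}$ such that all the maps $b_{\tau,1}b_i$ are similarities of ratio $c$. We make these choices for the finitely many cubes $\sigma$ of $M$ and $\tau$ of $M_\la$. Take $\omega>0$ such that the isotopies are supported in $(\frac12-2\omega)\sigma$ and $(\frac12-2\omega)\tau^*$, and these sets contain the images of the $a_i$ and the $b_i$, respectively. Define
\begin{alignat*}{2}
\mathcal A(u,v)&:=(a_{\sigma,\theta(v)}(u),v)&\qquad&\text{on }(\tfrac12-2\omega)\sigma\times(\tfrac12+\omega)\sigma^*,\\
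\mathcal B(u,v)&:=(u,b_{\tau,\theta(u)}(v))&&\text{on }(\tfrac12+\omega)\tau\times(\tfrac12-2\omega)\tau^*,
\end{alignat*}
and extend both maps by the identity. Here $\theta$ is a PL cutoff function, equal to one on the cone scaled by $\frac12$ and to zero on the boundary of the cone scaled by $\frac12+\omega$.

In each line the regions corresponding to different cubes are disjoint, as one sees by comparing the absolute values of the cubical coordinates with $\frac12$. So $\mathcal A$ and $\mathcal B$ are PL homeomorphisms isotopic to the identity. They preserve every handle. Indeed, in the first region the handles containing $(u,v)$ depend only on $v$, and in the second one only on $u$. Therefore $F:=\mathcal BF_2\mathcal A$ satisfies \eqref{eq:index}. It also satisfies \eqref{eq:boxes}, where now the $a_i$ and the $b_i$ are similarities of ratios $c\la^{-\mu}$ and $c$. Hence there is an integer $C_0$, independent of $\la$, such that
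\begin{equation}
\label{eq:good}
\|dF_x\|\le C_0\la^\mu,\qquad\|(dF_x)^{-1}\|\le C_0
\end{equation}
for almost every $x$ such that $x$ and $F(x)$ lie in handles of the same index.

The map $F$ is bi-Lipschitz, with some constant $\Lambda_0\ge1$ depending on $\la$. For almost every $x$, all the points $F^j(x)$ are interior to handles and $F$ is differentiable at them. By \eqref{eq:index} the index of the handle does not increase along the orbit, so it changes at most $n$ times. At all the other steps \eqref{eq:good} applies. The chain rule gives the result with $\Lambda=\Lambda_0^n$.
\end{proof}

\subsection{The conjugacy}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $F$ as in Proposition~\ref{prop:iterates}, and $j\ge1$ such that $\Lambda\le2^j$. Then $E:=\delta_{(4C_0)^j}\circ F^j$ is an $R$-map with $R=(4C_0\la)^j$, and
\[
\Lip(E^{-1})\le\tfrac12,\qquad\Lip(E)\le L:=\big(2C_0(4C_0)^s\la^\mu\big)^j.
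\]
The quotient $\log R/\log L$ does not depend on $j$ and tends to $1/\mu$ as $\la\to\infty$. We fix $\la$ so that it is larger than $\alpha$.

The function $d_c(E(x),\delta_R(x))$ is continuous and $\Ga$-invariant, hence bounded. So the equivariant maps $f_i:=\delta_R^{-i}E^i$ satisfy $d_c(f_{i+1}(x),f_i(x))\le CR^{-i}$. They converge uniformly to a continuous equivariant map $f$ such that $fE=\delta_Rf$ and $d_c(f(x),x)\le C_1$ for all $x$. Consequently
\begin{equation}
\label{eq:conj}
\big|R^i\,d_c(f(x),f(y))-d_c(E^i(x),E^i(y))\big|\le2C_1,\qquad i\ge0.
\end{equation}
If $x\ne y$, then $d_c(E^i(x),E^i(y))\ge2^id_g(x,y)$ is unbounded, and so $f(x)\ne f(y)$. As $f$ is injective and proper, it is a homeomorphism onto $G$ by invariance of domain.

If $0<d_g(x,y)\le1$, choose $i\ge0$ with $L^{-i-1}<d_g(x,y)\le L^{-i}$. Then $d_g(E^i(x),E^i(y))\le1$, so that $d_c(E^i(x),E^i(y))$ is bounded by a constant. By \eqref{eq:conj},
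\[
d_c(f(x),f(y))\le CR^{-i}\le CL^{-\alpha i}\le CL^\alpha d_g(x,y)^\alpha.\qedhere
\]
\end{proof}

\begin{remark}
The last three terms of an admissible sequence can always be replaced by $Q-2$, $Q-1$, $Q$. Since $(n-2)/(Q-2)\le(n-1)/(Q-1)\le n/Q$, Theorems~\ref{th:integrable} and \ref{th:main} imply \eqref{intro:lower}. Moreover, the homeomorphisms $\delta_tf\delta_t^{-1}$ are locally $\alpha$-H\"older and converge uniformly to the identity as $t\to0$.
\end{remark}

\section{The H\"older exponent of jet groups and other examples}
\label{sc:examples}

\begin{theorem}
\label{th:jets}
Let $m,p,r\ge1$, and for $0\le l\le m$ set
\[
n_l:=p+r\binom{p+l}{l},\qquad Q_l:=p+r\sum_{i=0}^l(m+1-i)\binom{p+i-1}{i}.
\]
Then $\alpha(J^m(\rr^p,\rr^r))=\min_ln_l/Q_l$. The exponent of a product of jet groups and a Euclidean space is the smallest exponent of its factors.
\end{theorem}

\begin{proof}
The vertical fields $\ptl/\ptl u^a_I$ with $|I|>l$ generate an abelian subgroup $H_l$, invariant under dilations, of dimension $n-n_l$ and degree $Q-Q_l$. By Theorem~\ref{th:upper} the exponent is at most $n_l/Q_l$.

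The sequence \eqref{eq:dk} is admissible by Proposition~\ref{prop:jets}, and it has $d_n=Q$ and $d_{n-1}=Q-1$. If $(p,r)\ne(1,1)$ there are at least two vertical fields of degree one, and so $d_{n-2}=Q-2$. If $p=r=1$ we have $d_{n-2}=Q-3$. In both cases the sequence is integrable by Theorem~\ref{th:integrable}, and Theorem~\ref{th:main} shows that the exponent is at least $\min_kk/d_k$. Now $k/d_k=1$ for $k\le p$. Between two consecutive numbers of the list $p,n_0,\ldots,n_m$ the function $k\mapsto d_k$ is affine, and so $k/d_k$ is monotone. Since $d_{n_l}=Q_l$, the two bounds agree.

For a product, the lower bound is obtained from the product of the homeomorphisms. The upper bound follows from Theorem~\ref{th:upper} applied to the product of a subgroup $H_l$ of one factor with all the other factors.
\end{proof}

\begin{corollary}
\label{cor:general}
Let $G$ be a rational Carnot group of step $s\ge2$. Then
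\begin{equation}
\label{eq:general}
\alpha(G)\ge\min\Big\{\frac{n-2}{Q-2},\ \min_{1\le k\le n}\frac{k}{1+w_1+\cdots+w_{k-1}}\Big\}
\end{equation}
and $\alpha(G)>1/s$. If $s=2$ and $r=\dim V_2$, then $\alpha(G)\ge(r+1)/(2r+1)$, with equality for $J^1(\rr,\rr^r)$.
\end{corollary}

\begin{proof}
Inequality \eqref{eq:general} follows from \eqref{intro:lower} and Proposition~\ref{prop:ruled}. We have $e_k<sk$. The number $(Q-2)/(n-2)$ is the mean of $w_1,\ldots,w_{n-2}$, so it equals $s$ only if $s=2$ and $\dim V_1=2$. In that case $G=J^1(\rr,\rr)$ and the assertions follow from Theorem~\ref{th:jets}. If $s=2$ and $\dim V_1\ge3$, then $Q-2=e_{n-2}$, and $e_k=\min\{2k-1,k+r\}$, so that $k/e_k$ is smallest for $k=r+1$. The case of equality follows from Theorem~\ref{th:jets}.
\end{proof}

\begin{example}[Engel structures]
The Engel group is $J^2(\rr,\rr)$. The quotients $n_l/Q_l$ are $2/4$, $3/6$ and $4/7$, so its exponent is $1/2$, whereas a diffeomorphism only gives $1/3$. By Engel's normal form, every sub-Riemannian Engel manifold is locally bi-Lipschitz equivalent to this group. So its exponent is also $1/2$. This applies to the structure on $\rr^2\times\mathbb S^1\times\rr$ studied in \cite[\S~4.3]{CGR}. The relevant surfaces in the construction are ruled and have degree at most four, like those considered there.
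\end{example}

\begin{example}[Model filiform groups]
For $G=J^m(\rr,\rr)$ we obtain
\[
\frac1{\alpha(G)}=\max_{1\le j\le m+1}\frac{1+j(m+1)-j(j-1)/2}{j+1}=m-\sqrt{2m}+O(1).
\]
For $m=3,4,5$ the exponents are $3/8$, $3/10$ and $1/4$. The isoperimetric bound $(n-1)/(Q-1)$ equals $2/(m+2)$, and so does the threshold $2/(s+1)$ of the discs in \cite{WY}. For $m\ge3$ the exponent is strictly smaller, so it is determined by cells of intermediate dimension.
\end{example}

\begin{example}[First order jets]
The step two group $J^1(\rr^p,\rr^r)$ has exponent $(p+r)/(p+2r)$. Hence every rational number in $(1/2,1)$ is the H\"older exponent of a Carnot group of step two.
\end{example}

\begin{example}[Low dimensions]
By the classification in \cite{LT}, every Carnot group of dimension at most five is a product of jet groups and a Euclidean space, except for the free group of rank two and step three. For the latter our estimates give $3/8\le\alpha(G)\le4/9$.

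The estimates can also be sharp outside this class of products. The group of unipotent upper triangular $4\times4$ matrices has degrees $3,2,2,1,1,1$, and \eqref{eq:general} gives $\alpha(G)\ge1/2$. It contains a horizontal subgroup of dimension two, so Theorem~\ref{th:upper} gives $\alpha(G)\le4/8$. Therefore its exponent is $1/2$.
\end{example}

\end{document}
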